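\documentclass[a4paper,11pt]{article}

\usepackage[left=3cm, right=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PG}{PG}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}

\title{Lattices in $\tilde{A}_2$-buildings over translation planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite Andr\'e plane, every finite nearfield plane, and every finite projective plane with a large enough collineation group of a suitable kind is the residue at all vertices of an $\tilde{A}_2$-building with a vertex-transitive lattice. When $q$ is a square prime power, this gives at least $2^{(1-o(1))\sqrt q}$ planes of order $q$. Planes of large odd order coming from self-polar spreads, such as flock planes, are realized with three orbits of vertices. An arbitrary translation plane of order $q$ is realized, in a building with a cocompact lattice, at all vertices except a proportion $q^{-4}$.
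\end{abstract}

\tableofcontents

\section{Introduction}

The vertices of an $\tilde{A}_2$-building have types in $\Z/3\Z$. The neighbors of types $i+1$ and $i-1$ of a vertex of type $i$ are the points and lines of a projective plane, its \textbf{residue plane}. An automorphism is \textbf{type-rotating} if it adds a constant to the types.

Ronan's construction \cite{Ron86} puts no restriction on the residue planes, but it produces no group. Kantor \cite[p.~124]{Kan86} asked for buildings with non-Desarguesian residue planes and a cocompact lattice, and Howie \cite[Question~6.12]{How89} asked, in other words, for such a lattice to be simply transitive on vertices. Radu \cite{Rad17} answered both questions by a computer search. In his building, every residue plane is the Hughes plane of order~$9$. The infinite families of exotic buildings in \cite{Ess13,Wit17,BCL19,Lou24} have Desarguesian residues, and we have found no second non-Desarguesian example in the literature. The natural problem is now the following.

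\begin{question*}
Is every finite projective plane the residue plane at all vertices of some $\tilde{A}_2$-building with a cocompact lattice?
\end{question*}

We answer it positively for large classes of planes. Call a collineation group \textbf{tame} if it fixes either a non-incident point-line pair or the three vertices of a triangle, and acts freely on the points and on the lines in general position with respect to these (see Definition~\ref{def:tame}).

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\Pi$ be a finite projective plane of order $q$, and assume that
\begin{enumerate}[(a)]
\item $\Pi$ is an Andr\'e plane (for instance a Hall plane) or a nearfield plane, or
\item $\Pi$ has a tame collineation group of order at least $Cq$.
\end{enumerate}
Then there are an $\tilde{A}_2$-building $\Delta$ and a group $\Gamma\leq\Aut(\Delta)$ such that:
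\begin{enumerate}[(1)]
\item The residue plane at every vertex of $\Delta$ is isomorphic to $\Pi$.
\item The group $\Gamma$ is transitive on the vertices of $\Delta$, with finite stabilizers.
\item The elements of $\Gamma$ are type-rotating.
\end{enumerate}
\end{theorem}

Case (b) assumes no coordinates for $\Pi$. It applies, for instance, to all generalized twisted field planes with a large enough center (Example~\ref{ex:large}). Case (a) yields a great many planes.

\begin{corollary}\label{cor}
If $q$ is the square of a prime power, the conclusion of Theorem~\ref{main} holds for at least $2^{\sqrt q-1-4(\log_2q)^2}$ pairwise non-isomorphic planes of order $q$. It also holds for all four planes of order $9$.
\end{corollary}

In the next result, the only collineations that we use form a group of order $\sqrt q-1$.

\begin{theorem}\label{polar}
Let $r$ be a sufficiently large odd prime power, and let $\Pi$ be the translation plane of a spread of $\PG(3,r)$ that is invariant under a symplectic polarity. Then $\Pi$ is the residue plane at every vertex of an $\tilde{A}_2$-building admitting a cocompact lattice with three orbits of vertices.
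\end{theorem}

This includes the planes of all flocks of a quadratic cone over these fields (Example~\ref{ex:flock}). Our last result covers every finite translation plane, at the price of a few exceptional vertices. Proportions are measured by covolume: the $\Gamma$-orbit of a vertex $v$ has weight $1/|\Gamma_v|$.

\begin{theorem}\label{elation}
Let $\Pi$ be a plane of prime power order $q$ having a group of $q$ elations with a common center and a common axis. This holds for all finite translation planes and their duals. Then there is an $\tilde{A}_2$-building with a cocompact lattice $\Gamma$ whose residue plane is $\Pi$ at a proportion $1-q^{-4}$ of the vertices, and $\PG(2,q)$ at the others.
\end{theorem}

No computer is used. Two limitations should be stated. First, the Question remains open in general, even for translation planes. Second, unlike Radu's lattice, those constructed here have non-trivial vertex stabilizers, and we do not know whether they are virtually torsion-free. Our results therefore concern Kantor's problem, in the form given in \cite{Rad17}, and not Howie's question.

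\section{Previous work on the subject}

A triangle presentation, in the sense of Cartwright, Mantero, Steger and Zappa \cite{CMSZ}, matches the points of a plane with its lines and groups its flags into triples. It yields a building with a simply transitive group. One exists for every finite Desarguesian plane \cite[\S4]{CMSZ}. The constructions of Ronan \cite{Ron84} and Kantor \cite{Kan86} match orbits of Singer groups instead, and Essert \cite{Ess13} expressed them in terms of complexes of groups. We follow Essert's method, but our groups are allowed to fix points and lines.

\subsection{Building associated to a gluing datum}

Let $Y$ be a finite connected $2$-complex with vertices typed by $\Z/3\Z$. We assume that each edge goes from a vertex of some type $i$ to a vertex of type $i+1$, and that each face is a triangle with one vertex of each type. Multiple edges and faces are allowed.

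\begin{definition}\label{def:datum}
A \textbf{gluing datum} on $Y$ consists of a finite group $\mathbf G$ together with:
\begin{itemize}
\item for each vertex $v$, a finite projective plane $\Pi_v$ and a subgroup $G_v\leq\mathbf G$ acting on it by collineations, at least one of these actions being faithful;
\item for each edge $e$ from $v$ to $w$, a point $p_e$ of $\Pi_v$ and a line $\ell_e$ of $\Pi_w$;
\item for each face $f$ and each vertex $v$ of $f$, a flag $F_{f,v}$ of $\Pi_v$.
\end{itemize}
The following conditions are required.
\begin{enumerate}[(G1)]
\item The points, lines and flags attached to a vertex $v$ represent each $G_v$-orbit of points, lines and flags of $\Pi_v$ exactly once.
\item The stabilizers of $p_e$ in $G_v$ and of $\ell_e$ in $G_w$ are the same subgroup $G_e$ of $\mathbf G$.
\item The three flags of a face $f$ have the same stabilizer $G_f$. If the edge $e$ from $v$ to $w$ is a side of $f$, there are $g\in G_v$ and $g'\in G_w$, both centralizing $G_f$, such that $p_e\in gF_{f,v}$ and $\ell_e\in g'F_{f,w}$.
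\end{enumerate}
\end{definition}

When the stabilizers are trivial, (G2) and (G3) only involve orbits. We then specify orbits and leave the representatives arbitrary.

\begin{proposition}\label{prop:glue}
A gluing datum on $Y$ gives an $\tilde{A}_2$-building $\Delta$ and a type-preserving group $\Gamma^0\leq\Aut(\Delta)$ with quotient $Y$. A vertex above $v$ has residue plane $\Pi_v$ and stabilizer isomorphic to $G_v$.

Suppose moreover that $Y$ has an automorphism $\alpha$ of order $3$ which raises types by $1$ and preserves the datum. Then $\Gamma^0$ has index $3$ in a type-rotating group $\Gamma\leq\Aut(\Delta)$ inducing $\langle\alpha\rangle$ on $Y$.
\end{proposition}

\begin{proof}
We use the conventions of \cite[Chapter~III.$\mathcal C$]{BH99}. By (G2) and (G3), we have $G_f\leq G_e\leq G_v$ whenever $v\in e\subset f$. Take these inclusions as the monomorphisms of a complex of groups over $Y$. As twisting element $g_{v,e,f}$, take the element of $G_v$ provided by (G3). It centralizes $G_f$, as it must, and there is no cocycle condition in dimension~$2$.

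In the local development at $v$ \cite[III.$\mathcal C$.4.20]{BH99}, the vertices of the link are the cosets $gG_e$ and its edges are the cosets $gG_f$, with $g\in G_v$. The ends of $gG_f$ are the cosets $gg_{v,e,f}^{-1}G_e$, for the two sides $e$ of $f$ at $v$. Send $gG_f$ to $gF_{f,v}$. Send $gG_e$ to $gp_e$ or $g\ell_e$, according to whether $e$ leaves or enters $v$. By (G1) and (G3), this identifies the link with the incidence graph of $\Pi_v$.

Give each face the metric of an equilateral Euclidean triangle. The vertex links have girth $6\cdot\pi/3=2\pi$, and the local development along an edge is a union of triangles sharing that edge. So the complex of groups is non-positively curved, and hence developable \cite[III.$\mathcal C$.4.17]{BH99}. Let $\Delta$ be its simply connected development and $\Gamma^0$ its fundamental group. Then $\Delta$ is CAT(0). It is simplicial, since geodesics are unique and the links have no multiple edges. By the local characterization of buildings \cite{Tit81}, it is an $\tilde{A}_2$-building. The action of $\Gamma^0$ is faithful because some $G_v$ acts faithfully on $\Pi_v$.

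For the last statement, note that $\alpha$ permutes the triples $(v,e,f)$ freely, so the twisting elements can be chosen $\alpha$-invariant. Then $\alpha$ acts on the universal group $U$ of the complex of groups, and $U\rtimes\langle\alpha\rangle$ acts on the development associated to $U$. This development is a disjoint union of copies of $\Delta$, permuted transitively by $U$ with stabilizer $\Gamma^0$. Take for $\Gamma$ the stabilizer of one copy in $U\rtimes\langle\alpha\rangle$.
\end{proof}

\subsection{Matchings and triangle decompositions}

An $m\times m$ matrix with non-negative integer entries is \textbf{$d$-regular} if all its row and column sums are $d$. By K\H{o}nig's theorem, it is then a sum of $d$ permutation matrices. By Hall's theorem, a bipartite graph with two parts of size $m$ and minimum degree at least $m/2$ has a perfect matching.

We also need the following theorem of Barber, K\"uhn, Lo, Osthus and Taylor \cite[Theorem~1.2(i)]{BKLOT}, which builds on work of Bowditch and Dukes.

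\begin{theorem}[Barber--K\"uhn--Lo--Osthus--Taylor]\label{thm:dense}
There exists $m_0$ such that the following holds for $m\geq m_0$. Consider a tripartite graph with three parts of size $m$. Suppose that each vertex has equally many neighbors in the two other parts, and at least $0.97m$ in each. Then the edges can be partitioned into triangles.
\end{theorem}

\section{The strategy}

We divide the plane by a tame group. The flags with a non-trivial stabilizer can be grouped into faces in a canonical way. The remaining flags are described by a matrix of integers, and the existence of a building becomes a property of this matrix.

\subsection{Decomposable matrices}

We view an $m\times m$ matrix $M$ with non-negative integer entries as a directed graph with $M(j,k)$ arcs from $j$ to $k$. We write $I$ for the identity matrix and $J$ for the all-ones matrix. For a permutation $\pi$, the matrix $[\pi]$ has its ones at the positions $(j,\pi(j))$.

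\begin{definition}
The matrix $M$ is \textbf{decomposable} if there is a permutation $\rho$ of its arcs such that $\rho^3=1$ and each arc $a$ ends where $\rho(a)$ starts. Equivalently, the arcs can be partitioned into loops and closed walks of length $3$.
\end{definition}

Sums of decomposable matrices are decomposable.

\begin{lemma}\label{lem:basic}
The following matrices are decomposable:
\begin{enumerate}[(i)]
\item $I$ and $J$;
\item $3(J-I)$, if $m\neq2$;
\item $R+2J$, if $R$ is $m$-regular;
\item $A_1+A_2+A_3$, if $m\geq m_0$ and the $A_i$ are $a$-regular $(0,1)$-matrices with $a\geq0.97m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The arcs of $I$ are loops. For $J$, use indices in $\Z/m\Z$ and put $\rho(j,k)=(k,-j-k)$.

(ii) For $m\neq 2$ there is a Latin square $*$ of order $m$ with $j*j=j$ for all $j$ (see \cite{DK74}). Use the walks $j\to k\to j*k\to j$ with $j\neq k$.

(iii) Write $R=[\pi_1]+\dots+[\pi_m]$, and use the walks $j\to\pi_l(j)\to l\to j$ for all $j$ and $l$.

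(iv) Apply Theorem~\ref{thm:dense} to the graph in which $A_i$ joins part $i$ to part $i+1$.
\end{proof}

\subsection{The orbit matrix of a tame group}

\begin{definition}\label{def:tame}
A \textbf{frame} in $\Pi$ consists of points $o_1,\dots,o_c$ and lines $\omega_1,\dots,\omega_c$ of one of two kinds. Either $c=1$ and $o_1\notin\omega_1$, or $c=3$ and the $o_i$ are the vertices of a triangle, with $\omega_i$ the side opposite to $o_i$.

A point is \textbf{regular} if it is none of the $o_i$ and lies on none of the $\omega_i$. Regular lines are defined dually. A group $G\leq\Aut(\Pi)$ is \textbf{tame} if it fixes all the elements of some frame, and acts freely on the regular points and on the regular lines.
\end{definition}

Fix a tame group $G$ and its frame, and put $d=q+1-c$. The number $n$ of regular points is $q^2-1$ if $c=1$ and $(q-1)^2$ if $c=3$. There are as many regular lines, and each of them contains $d$ regular points. Put $m=n/|G|$. Number the orbits of regular points $P_1,\dots,P_m$ and the orbits of regular lines $L_1,\dots,L_m$.

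\begin{definition}
The \textbf{orbit matrix} $M$ is defined by letting $M(j,k)$ be the number of $G$-orbits of flags with line in $L_j$ and point in $P_k$.
\end{definition}

As the action is free, $M(j,k)$ is the number of points of $P_k$ on any line of $L_j$. It is also the number of lines of $L_j$ through any point of $P_k$. Thus $M$ is $d$-regular.

A \textbf{side point} is a point $s$ of some $\omega_i$ that does not belong to the frame. For such a point, the line $so_i$ has the same stabilizer as $s$. There are $q-1$ regular points on $so_i$ and $q-1$ regular lines through $s$.

\begin{definition}
A permutation $\pi$ of $\{1,\dots,m\}$ is \textbf{$i$-admissible} if, for all $j$, all $p\in P_j$ and all $\ell\in L_{\pi(j)}$, the side points $po_i\cap\omega_i$ and $\ell\cap\omega_i$ are in the same $G$-orbit.
\end{definition}

Such permutations exist. Indeed, an orbit $O$ of side points on $\omega_i$ is obtained in this way from $|O|(q-1)/|G|$ of the orbits $P_j$, and from the same number of the orbits $L_k$.

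\subsection{From the orbit matrix to a building}

\begin{proposition}\label{prop:matrix}
Suppose that, for some numbering of the orbits, there are $i$-admissible permutations $\pi_i$ $(1\leq i\leq c)$ such that $M-\sum_i[\pi_i]$ is non-negative and decomposable. Then the conclusion of Theorem~\ref{main} holds for $\Pi$, with vertex stabilizers isomorphic to $G$.
\end{proposition}

\begin{proof}
Pick a representative $s$ of each orbit of side points. We introduce labels, each carrying a point and a line with the same stabilizer:
\begin{itemize}
\item the label $o_i$ carries $o_i$ and $\omega_i$;
\item the label $s$, for a representative $s\in\omega_i$, carries $s$ and $so_i$;
\item the label $j\in\{1,\dots,m\}$ carries a point of $P_j$ and a line of $L_j$.
\end{itemize}
Every orbit of points and every orbit of lines is represented once. Regard an orbit of flags as an arc from the label of its line to the label of its point. We partition these arcs into loops and closed walks of length $3$, as follows.
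\begin{enumerate}[(i)]
\item If $c=3$, the six flags of the triangle form the walks $o_1\to o_2\to o_3\to o_1$ and $o_1\to o_3\to o_2\to o_1$.
\item For each representative $s\in\omega_i$, the flags $(s,\omega_i)$, $(s,so_i)$ and $(o_i,so_i)$ form a walk $o_i\to s\to s\to o_i$.
\item For each $i$ and $j$, take the orbit of the flags $(p,po_i)$ with $p\in P_j$, one arc of $M$ from $j$ to $\pi_i(j)$, and the orbit of the flags $(\ell\cap\omega_i,\ell)$ with $\ell\in L_{\pi_i(j)}$. By admissibility, they form a walk $s\to j\to\pi_i(j)\to s$. The arcs of $M$ used here can be chosen distinct, since $M\geq\sum_i[\pi_i]$.
\item The remaining arcs form the matrix $M-\sum_i[\pi_i]$, which is decomposable.
\end{enumerate}
Here (i) and (ii) use up the flags with no regular element, and (iii) uses up those with exactly one. Let $\rho$ be the resulting permutation of the orbits of flags.

Let $Y$ have three vertices $v_0,v_1,v_2$, each with the plane $\Pi$ and the group $G$. For each label and each $t\in\Z/3\Z$, add an edge from $v_t$ to $v_{t+1}$. For each orbit of flags $F$, add a face with $\rho^t(F)$ at $v_t$. Its side from $v_t$ to $v_{t+1}$ is the edge labeled by the end of the arc $\rho^t(F)$.

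Conditions (G1) and (G2) hold by construction. In (i) and (ii), we use the displayed flags as representatives. They consist of points and lines carried by labels, and their stabilizers are $G$ and $G_s$ respectively. So (G3) holds with $g=g'=1$. In (iii) and (iv), each flag has a regular element, so the stabilizers are trivial and (G3) holds again. The rotation $v_t\mapsto v_{t+1}$ preserves the datum, and Proposition~\ref{prop:glue} applies.
\end{proof}

Step (iii) is modeled on the classical prolongation of a Latin square along a transversal \cite{DK74}.

\section{The buildings and their lattices}

We prove Theorem~\ref{main}(a) and Corollary~\ref{cor} in \S\ref{sub:andre}, and Theorem~\ref{main}(b) in \S\ref{sub:large}. Theorems~\ref{polar} and~\ref{elation} are proved in \S\ref{sub:polar} and \S\ref{sub:elation}. For background on the planes involved, see \cite{Lun80}.

\subsection{Andr\'e planes and nearfield planes}\label{sub:andre}

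By \cite[\S4]{CMSZ}, we may assume that $\Pi$ is not Desarguesian. In both families, we use the frame formed by the two coordinate axes and the line at infinity. The regular points are the points $(x,y)$ with $xy\neq0$. The non-vertical affine lines are denoted $[a,b]$, and the regular ones are those with $ab\neq0$.

\medskip\noindent\emph{Nearfield planes.} Let $K$ be a finite nearfield of order $q$, with $(x+y)a=xa+ya$. The line $[a,b]$ has equation $y=xa+b$. For $\alpha,\beta\in K^\times$, the map $(x,y)\mapsto(x\alpha,y\beta)$ sends $[a,b]$ to $[\alpha^{-1}a\beta,b\beta]$. These maps form a tame group with $m=1$. Hence $M-\sum_i[\pi_i]$ consists of $q-5\geq0$ loops, and Proposition~\ref{prop:matrix} applies.

\medskip\noindent\emph{Andr\'e planes.} Let $N\colon\F_q\to\F_r$ be the norm onto a subfield, and let $\sigma\colon\F_r\to\mathrm{Gal}(\F_q/\F_r)$ be an arbitrary function. In the associated Andr\'e plane, $[a,b]$ has equation
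\[y=x^{\sigma(N(a))}a+b.\]
Since the plane is not Desarguesian, we have $3\leq r<q$. Put $\kappa=(q-1)/(r-1)\geq r+1$.

Let $G$ consist of the maps $(x,y)\mapsto(\alpha x,\beta y)$ with $N(\alpha)=N(\beta)\neq0$. Such a map sends $[a,b]$ to $[a',\beta b]$, where $a'=\beta a/\alpha^{\sigma(N(a))}$ has the same norm as $a$. So $G$ is a tame collineation group, and $m=r-1$. Its regular orbits are
\[P_t=\{(x,y)\mid xy\neq 0,\ N(y/x)=t\},\qquad L_t=\{[a,b]\mid b\neq0,\ N(a)=t\}\qquad(t\in\F_r^\times).\]
As $(x,y)$ runs through the regular points of a regular line $[a,b]$, the element $y/x^{\sigma(N(a))}$ takes each value of $\F_q\setminus\{0,a\}$ once. Its norm is $N(y/x)$. Therefore
\[M=\kappa J-I.\]

Let $o_1$ be the origin. The line joining $o_1$ to a point of $P_t$ has a slope of norm $t$, and $G$ is transitive on these slopes. So $\pi_1=\mathrm{id}$ is $1$-admissible. Moreover, $G$ is transitive on the side points of each axis, so $\pi_2$ and $\pi_3$ may be chosen freely.

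If $r=3$, let $\pi_2=\pi_3$ be the transposition. Then $M-\sum_i[\pi_i]=(\kappa-2)J$, which is decomposable. If $r\geq4$, let $\pi_2=\pi_3=\mathrm{id}$. Then
\[M-\sum_i[\pi_i]=\kappa J-4I=(\kappa-6)J+6(J-I)+2I,\]
which is decomposable by Lemma~\ref{lem:basic} when $\kappa\geq6$. The only remaining case is $r=4$, $\kappa=5$. There the matrix is $5(J-I)+I$ with $m=3$, and $J-I$ consists of two closed walks of length $3$. Proposition~\ref{prop:matrix} now gives Theorem~\ref{main}(a).

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $q=r^2=p^e$ with $p$ prime. The restrictions of $\sigma$ to $\F_r^\times$ give $2^{r-1}$ distinct spreads of $\F_q^2$. Two spreads give isomorphic projective planes only if an additive bijection maps one onto the other (see \cite[Chapter~I]{Lun80}). There are at most $p^{4e^2}\leq2^{4(\log_2q)^2}$ such bijections, which gives the bound.

The planes of order $9$ are the Desarguesian plane, the Hughes plane, the Hall plane and its dual \cite{LKT91}. The first two are covered by \cite{CMSZ} and \cite{Rad17}, and the third is an Andr\'e plane. For the fourth, replace each type $i$ by $-i$.
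\end{proof}

\subsection{Large tame groups}\label{sub:large}

We keep the notation of the previous section, and let $\mu=d/m$ be the average entry of $M$. The incidence axioms force most entries to be close to $\mu$.

\begin{lemma}\label{lem:variance}
If $d\geq 1$, the sum of $(M(j,k)-\mu)^2$ along any row or column is at most $3\mu m$.
\end{lemma}

\begin{proof}
Fix $\ell\in L_j$. The sum $\sum_kM(j,k)^2$ counts the pairs $(p,g)$, with $p$ regular and $g\in G$, such that $p\in\ell\cap g^{-1}\ell$. The element $g=1$ contributes $d$, and each other element contributes at most $1$. Since $m|G|=n\leq(d+1)^2$, we get
\[\sum_k(M(j,k)-\mu)^2\leq d+|G|-1-\frac{d^2}{m}\leq d-1+\frac{2d+1}{m}\leq3d.\]
The argument for columns is dual.
\end{proof}

Assume now that $|G|\geq Cq$. Then $q>C$, since $|G|<q^2$. Also $\mu=d|G|/n\geq|G|/(4d)\geq C/4$. Fix $\delta=10^{-3}$, and increase the constant $m_0$ of Theorem~\ref{thm:dense} so that $m_0\geq1000$. Each inequality below that requires $\mu$ to be large holds once $C$ is large in terms of $\delta$ and $m_0$.

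\medskip\noindent\emph{The case $m<m_0$.} Take any numbering and any admissible $\pi_i$. Choose an integer $0\leq e<3m$ such that $d-c-e=3am$ with $a\in\Z$, and put $M'=M-\sum_i[\pi_i]-eI$. By Lemma~\ref{lem:variance}, every entry of $M'$ is at least
\[\mu-\sqrt{3\mu m_0}-3-3m_0\geq2\mu/3\geq2a.\]
So $M'-2aJ$ is non-negative and $am$-regular, and it is a sum of $a$ matrices that are $m$-regular. By Lemma~\ref{lem:basic}(iii), $M'$ is decomposable. Hence so is $M'+eI$, and Proposition~\ref{prop:matrix} applies.

\medskip\noindent\emph{The case $m\geq m_0$.} Call a position $(j,k)$ \textbf{bad} if $M(j,k)<(1-\delta)\mu$, and \textbf{good} otherwise. By Lemma~\ref{lem:variance}, each row and each column has at most $3m/(\delta^2\mu)\leq\delta m$ bad positions.

\begin{lemma}\label{lem:number}
The orbits can be numbered, and admissible permutations $\pi_i$ chosen, so that all the positions $(j,j)$ and $(j,\pi_i(j))$ are good.
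\end{lemma}

\begin{proof}
Start with any numbering and any admissible $\pi_i$. Renumbering the line orbits by a permutation $\tau$ replaces $M(j,k)$ by $M(\tau(j),k)$ and $\pi_i$ by $\tau^{-1}\pi_i$.

Call $\tau$ \emph{allowed} if, for all $j$ and $i$, the position $(\tau(j),j)$ is good and $\tau(j)\neq\pi_i(j)$. Allowed permutations exist by Hall's theorem. A \emph{clash} of $\tau$ is a triple $(i,j,l)$ such that $\tau(l)=\pi_i(j)$ and $(\tau(j),l)$ is bad. We need an allowed permutation with no clash.

Take an allowed $\tau$ with as few clashes as possible, and suppose that some clash has third entry $k$. For $k'\neq k$, let $\tau'$ be obtained from $\tau$ by exchanging the values at $k$ and $k'$. It is allowed except for at most $2(\delta m+3)$ choices of $k'$.

Suppose that $\tau'$ is allowed and has a clash $(i,j,l)$ with $j$ or $l$ in $\{k,k'\}$. We have $j\neq l$, since $\tau'$ is allowed. We have $\{j,l\}\neq\{k,k'\}$, since otherwise $\pi_i(j)=\tau'(l)=\tau(j)$. So exactly one of $j,l$ is in $\{k,k'\}$, and one of the following positions is bad:
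\[(\tau\pi_i^{-1}\tau(k'),\,k),\qquad(\tau\pi_i^{-1}\tau(k),\,k'),\qquad(\tau(k'),\,\tau^{-1}\pi_i(k)),\qquad(\tau(k),\,\tau^{-1}\pi_i(k')).\]
In each of them, one coordinate does not depend on $k'$ and the other is an injective function of $k'$. As there are at most three values of $i$, this excludes at most $12\delta m$ further choices of $k'$.

Since $14\delta m+7<m$, there is a $k'$ for which $\tau'$ is allowed and has no clash involving $k$ or $k'$. Every clash of $\tau'$ is then a clash of $\tau$, and at least one has disappeared. This contradicts the choice of $\tau$.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $D=\lfloor\delta m\rfloor$ and $a=m-2D$. There is an $a$-regular $(0,1)$-matrix $A$ supported on good positions.
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, it suffices to show that any $x$ rows and $y$ columns have at least $a(x+y-m)$ good positions in common. By symmetry, assume $x\leq y$. There are at least $xy-Dx$ such positions, and
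\[xy-a(x+y-m)=(m-x)(m-y)+2D(x+y-m).\]
If $x\leq m-2D$, the right-hand side is at least $2Dx$. Otherwise $x+y-m>m-4D\geq m/2$, and it is at least $Dm$. In both cases it is at least $Dx$.
\end{proof}

\begin{lemma}\label{lem:batch}
If $R$ is $3t$-regular with $t\leq6\delta m$, then $3A+R$ is decomposable.
\end{lemma}

\begin{proof}
Write $R$ as a sum of $3t$ permutation matrices, and assign $t$ of them to each $i\in\Z/3\Z$. Start with $A_1=A_2=A_3=A$, and treat the permutations one at a time. For a permutation $\pi$ assigned to $i$, we look for a permutation $z$ such that
\[A_{i+1}(\pi(j),z(j))=1\quad\text{and}\quad A_{i+2}(z(j),j)=1\qquad\text{for all }j.\]
We then use the walks $j\to\pi(j)\to z(j)\to j$, and subtract the corresponding permutation matrices from $A_{i+1}$ and $A_{i+2}$.

Each $A_i$ is modified $2t$ times in all, so its row and column sums never fall below $a-2t\geq(1-14\delta)m$. Hence each $j$ has at least $(1-28\delta)m$ possible values $z(j)$, and each value is possible for at least that many $j$. So $z$ exists by Hall's theorem. At the end, the three matrices $A_i$ are $(a-2t)$-regular, and Lemma~\ref{lem:basic}(iv) applies.
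\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}(b)]
Number the orbits as in Lemma~\ref{lem:number}, and take $A$ from Lemma~\ref{lem:factor}. Choose $e\in\{0,1,2\}$ so that $3$ divides $d-c-e$, and put $M'=M-\sum_i[\pi_i]-eI$. This matrix is non-negative, and its entries at good positions are at least $(1-\delta)\mu-5\geq(1-2\delta)\mu$.

Let $b=\lfloor(1-2\delta)\mu/3\rfloor$. Then $M'-3bA$ is non-negative and $3h$-regular, for an integer $h$ with
\[3h\leq\mu m-\bigl((1-2\delta)\mu-3\bigr)(1-2\delta)m\leq(4\delta\mu+3)m.\]
Thus $h/b\leq5\delta m$, and $\lceil h/b\rceil\leq6\delta m$. By K\H{o}nig's theorem, $M'-3bA=R_1+\dots+R_b$, where each $R_l$ is $3t_l$-regular with $t_l\leq6\delta m$. By Lemma~\ref{lem:batch}, $M'=\sum_l(3A+R_l)$ is decomposable. So is $M'+eI$, and Proposition~\ref{prop:matrix} concludes the proof.
\end{proof}

\begin{example}\label{ex:large}
(1) A generalized twisted field plane \cite{Alb61} has lines $y=x\circ a+b$ on $\F_q^2$, where $x\circ a=xa-\gamma x^\sigma a^\tau$. Here $\gamma$ is a suitable constant, and $\sigma,\tau$ are automorphisms of $\F_q$ fixing a subfield $\F_r$. The maps $(x,y)\mapsto(\alpha x,\alpha\beta y)$ with $\alpha^\sigma\beta^\tau=\alpha\beta\neq0$ send $[a,b]$ to $[\beta a,\alpha\beta b]$, so they form a tame group. The homomorphism $(\alpha,\beta)\mapsto\alpha^\sigma\beta^\tau/(\alpha\beta)$ takes values of norm $1$ over $\F_r$, so this group has order at least $(q-1)(r-1)$. Theorem~\ref{main}(b) applies as soon as $r\geq2C+1$, whatever the dimension over $\F_r$.

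(2) Consider a spread of $\F_{q^2}$ by $\F_r$-subspaces that is invariant under multiplication by the subgroup of order $q+1$. Together with $\F_r^\times$, this subgroup generates a group $G$ of order at least $(q+1)(r-1)/2$. If $g\in G\setminus\{1\}$ fixes a line $v+S$, then $(g-1)v\in S=(g-1)S$, so $v\in S$. Hence $G$ is tame with respect to the origin and the line at infinity. The theorem again applies for $r\geq2C+1$.
\end{example}

\subsection{Self-polar spreads}\label{sub:polar}

\begin{proof}[Proof of Theorem~\ref{polar}]
Let $\mathcal S$ be the spread and $\perp$ the polarity. For a point $x$ of $\PG(3,r)$, let $S_x\in\mathcal S$ be the line containing it. Every plane of $\PG(3,r)$ contains exactly one line of $\mathcal S$. For the plane $x^\perp$, this line is $S_x^\perp$.

The affine points of $\Pi$ are the vectors of $\F_r^4$, and its affine lines are the cosets of the members of $\mathcal S$. The group $G=\F_r^\times$ of scalars is tame with respect to the origin and the line at infinity. Its orbits of regular points are the points of $\PG(3,r)$. Its orbits of regular lines correspond to the planes of $\PG(3,r)$, by taking spans. There is one orbit of flags with line orbit $x^\perp$ and point orbit $y$ if $y\in x^\perp\setminus S_x^\perp$, and none otherwise.

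Since $|\mathcal S|=r^2+1$ is even, so is the number of totally isotropic lines $S=S^\perp$ in $\mathcal S$. Let $\theta$ be a permutation of $\mathcal S$ that exchanges these lines in pairs and fixes the others. For a point $x$, put $\pi(x)=x^\perp\cap\theta(S_x)$. This is a single point outside $S_x^\perp$, because $\theta(S_x)\neq S_x^\perp$. We have $\pi^2=\mathrm{id}$, and $\pi(x)=x$ if $S_x$ is not totally isotropic.

Let $Y$ have three vertices, each with $\Pi$ and $G$. From each vertex to the next, put the following edges:
\begin{itemize}
\item an edge $o$, carrying the origin and the line at infinity;
\item an edge $e_S$ for each $S\in\mathcal S$, carrying the point at infinity of $\theta(S)^\perp$ and the line $S$;
\item an edge $e_x$ for each point $x$, carrying the point orbit $x$ and the line orbit $x^\perp$.
\end{itemize}
Starting at each of the three vertices, attach faces along the paths
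\[o\;e_S\;e_{\theta(S^\perp)}\quad(S\in\mathcal S)\qquad\text{and}\qquad e_{S_x}\,e_x\,e_{\pi(x)}\quad(x\in\PG(3,r)).\]
At each corner, the line of the incoming edge and the point of the outgoing edge determine a unique orbit of flags. For the corner from $e_{\pi(x)}$ to $e_{S_x}$, this is because $\pi(x)^\perp\supset\theta(S_x)^\perp$. The first family has stabilizer $G$ and uses once each flag with no regular element. The second family has trivial stabilizers and uses once each orbit of flags with exactly one regular element.

The orbits still unused at each vertex are the pairs $(x,y)$ with $y\in x^\perp\setminus S_x^\perp$ and $y\neq\pi(x)$. This relation is symmetric, since $y\in S_x^\perp$ means $S_y=S_x^\perp$. It is also irreflexive. Each related pair spans a totally isotropic line $\lambda\notin\mathcal S$. On such a line, $x$ is related to all points except at most three, namely $x$, $\pi(x)$ and $\lambda\cap S_x^\perp$.

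Take three copies of $\lambda$ and join related points in different copies. For large $r$, this graph satisfies the hypotheses of Theorem~\ref{thm:dense}. For each triangle $(x,y,z)$ of the resulting partition, attach a face along $e_xe_ye_z$, starting at the vertex of type $0$. Doing this for every $\lambda$ completes a gluing datum, and Proposition~\ref{prop:glue} applies.
\end{proof}

\begin{example}\label{ex:flock}
The spread of a flock of a quadratic cone consists of the line $x=0$ and the lines $y=Bx$ of $\F_r^2\oplus\F_r^2$, where $B$ runs over a set of matrices invariant under addition of scalar matrices \cite{GJ88}. For the symplectic form $\det(x,y')+\det(y,x')$, the line $x=0$ is totally isotropic, and the polar of $y=Bx$ is $y=(B-\mathrm{tr}(B)I)x$. So the spread is invariant under the polarity.
\end{example}

\subsection{Arbitrary translation planes}\label{sub:elation}

\begin{proof}[Proof of Theorem~\ref{elation}]
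Let $H$ be the given group of elations, with center $p_\infty$ and axis $\ell_\infty$. Denote by $p_j$ the other points of $\ell_\infty$ and by $\ell_j$ the other lines through $p_\infty$, where $j\in\Z/q\Z$. All of them are fixed by $H$. The points of $\ell_j$ other than $p_\infty$ form a free orbit $P_j$. The lines through $p_j$ other than $\ell_\infty$ form a free orbit $L_j$. There is exactly one orbit of flags of each of the kinds
\[(P_k,L_j),\quad(P_j,\ell_j),\quad(p_j,L_j),\quad(p_\infty,\ell_j),\quad(p_j,\ell_\infty),\quad(p_\infty,\ell_\infty),\]
and there are no others. The first three kinds are free, and the last three are fixed flags. In particular, this description does not depend on $\Pi$.

Let $T=\F_{q^2}^\times$ act by multiplication on the affine plane $\F_{q^2}$, and hence on $\PG(2,q)$. It fixes the origin $o$ and the line at infinity $\omega$. It is simply transitive on the set $P$ of regular points and on the set $L$ of regular lines. Fix a point $s\in\omega$. There are $q$ free orbits of flags of kind $(P,L)$, which we index by $\Z/q\Z$. There is one free orbit of each of the kinds $(P,os)$ and $(s,L)$. The three remaining orbits are those of $(s,os)$, $(o,os)$ and $(s,\omega)$, with stabilizer $\F_q^\times$.

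Let $H'$ be a second copy of $H$, and let $\mathbf G=H\times H'\times T$. For $i\in\Z/3\Z$, the vertices of type $i$ of $Y$ are:
\begin{itemize}
\item $u_{i,j}$ for $j\in\Z/q\Z$, with the plane $\Pi$ and the group $H$;
\item $v_i$, with the plane $\Pi$ and the group $H\times H'$ acting through $H'$;
\item $w_i$, with the plane $\PG(2,q)$ and the group $\mathbf G$ acting through $T$.
\end{itemize}
The edges are listed below, with the index $i$ omitted from their names. The last column shows that (G2) holds. At each vertex, every orbit of points and every orbit of lines occurs once.
\[
\begin{array}{c|cc|cc|c}
\text{edge}&\text{from}&\text{to}&\text{point}&\text{line}&\text{stabilizer}\\ \hline
x_{jk}&u_{i,j}&u_{i+1,k}&P_k&L_j&1\\
y_{jk}&u_{i,j}&u_{i+1,k}&p_{-j-k}&\ell_{-j-k}&H\\
a_j&u_{i,j}&v_{i+1}&p_\infty&L_j&H\\
a'_j&v_i&u_{i+1,j}&P_j&\ell_\infty&H\\
y'_j&v_i&v_{i+1}&p_j&\ell_j&H\times H'\\
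b&v_i&w_{i+1}&p_\infty&L&H\times H'\\
b'&w_i&v_{i+1}&P&\ell_\infty&H\times H'\\
z&w_i&w_{i+1}&s&os&H\times H'\times\F_q^\times\\
z'&w_i&w_{i+1}&o&\omega&\mathbf G
\end{array}
\]
The faces are listed in the next table. Each row gives a closed path and the flag orbits at the ends of its three edges. The paths in the first row start at type $0$. Those in the other rows are attached once for each starting type. In the fifth row we use the orbit of kind $(P,L)$ with index $j$.
\[
\begin{array}{l|ccc|c}
\text{path}&\multicolumn{3}{c|}{\text{flags}}&\text{stabilizer}\\ \hline
x_{jk}x_{kl}x_{lj}\quad(j+k+l\neq0)&(P_l,L_j)&(P_j,L_k)&(P_k,L_l)&1\\
y_{jk}x_{kl}x_{lj}\quad(j+k+l=0)&(P_l,\ell_l)&(P_j,L_k)&(p_l,L_l)&1\\
y_{jk}a_ka'_j&(p_\infty,\ell_{-j-k})&(P_j,L_k)&(p_{-j-k},\ell_\infty)&H\\
a'_ja_jy'_j&(p_\infty,\ell_\infty)&(p_j,L_j)&(P_j,\ell_j)&H\\
y'_j\,b\,b'&(p_\infty,\ell_j)&(P,L)&(p_j,\ell_\infty)&H\times H'\\
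b'\,b\,z&(p_\infty,\ell_\infty)&(s,L)&(P,os)&H\times H'\\
z\,z\,z'&(s,os)&(o,os)&(s,\omega)&H\times H'\times\F_q^\times
\end{array}
\]
At a vertex $u_{i,j}$, the first two rows use each free orbit of flags once, and the next two rows use each fixed flag once. At $v_i$, the same two tasks are performed by rows $3$--$4$ and rows $5$--$6$. At $w_i$, rows $5$--$7$ use each orbit of flags once. So (G1) holds.

For (G3), we may take $g=1$ at a flag fixed by the whole vertex group. At any other flag, we take $g$ in $H$, $H'$ or $T$, according to whether the vertex is some $u_{i,j}$, $v_i$ or $w_i$. The stabilizer of the face is then trivial in the first case and equal to $H$ in the second, while $T$ is central in $\mathbf G$. So $g$ always centralizes it.

Proposition~\ref{prop:glue} now gives a building and a cocompact lattice. For each type, the vertices $u_{i,j}$ have total weight $1$, the vertex $v_i$ has weight $q^{-2}$, and $w_i$ has weight $q^{-2}(q^2-1)^{-1}$. The sum is $q^2/(q^2-1)$, so the vertices above the $w_i$ form a proportion $q^{-4}$. All the other vertices have residue plane $\Pi$.
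\end{proof}

\end{document}
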